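\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{On flat chains and nuclear currents in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize, for every $k\ge1$, the metric $k$-currents on a space of finite Nagata dimension that are limits in mass of normal currents of a Lipschitz $(k-1)$-connected ambient space. They are exactly the nuclear currents of Bouafia and De Pauw, and also exactly the currents with nuclear boundary. For $k\ge2$ such a characterization was available only in $\R^d$. We also identify the space of boundaries, and we treat currents of infinite mass.

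We then show that the characterization fails in Hilbert space, where a normal current need not be nuclear. Nevertheless, in every infinite-dimensional Banach space a limit in mass of normal currents is the restriction of a cycle. This answers a question of Bate, Caputo, Tak\'a\v{c}, Valentine and Wald.
\end{abstract}

\maketitle

\section{Introduction}

The axioms by which Ambrosio and Kirchheim \cite{AK} define currents in a metric space are weak, and the main tools of the theory, such as homotopies and compactness, are developed for normal currents. One would therefore like to know which currents are limits in mass of normal currents. We call these \emph{flat chains}, because in $\R^d$ they correspond to the classical flat chains with finite mass.

According to the \emph{flat chain conjecture}, every metric $k$-current should be a flat chain. The question was raised in \cite{AK} for $\R^d$ and formulated for metric spaces in \cite[Conjecture 1.1]{BCTVW}, see also \cite{ARB}. The answer is positive for $k=d$ in $\R^d$ \cite{DPR}, and for $k=1$ in $\R^d$ \cite{Sch} and in all quasiconvex spaces \cite{BCTVW,ARB}. For $2\le k<d$ it was recently shown to be negative \cite{ABMT}. What remains is the problem of recognizing the flat chains among the metric currents.

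In $\R^d$ there are two solutions. Alberti and Marchese \cite{AM} give a pointwise condition on the orienting $k$-vector field. Bouafia and De Pauw \cite{BDP} prove that a current is a flat chain if and only if it is \emph{nuclear}, that is, an absolutely convergent series of tensor products of elements of Lipschitz-free spaces. This condition makes sense in any metric space. They propose it as a substitute for the continuity axiom of \cite{AK}, and they show that rectifiable currents always satisfy it. Their identification of nuclear currents with flat chains, however, relies on Calder\'on--Zygmund theory in $\R^d$. As far as we know, for $k\ge2$ neither inclusion has been established in more general spaces, and it was not known whether normal currents are nuclear.\\

We solve the problem for all spaces of finite Nagata dimension, and in particular for all doubling spaces. Definitions are collected in Section~\ref{s:prel}. All metric spaces are complete and separable, $k\ge1$, and $\nu_b$ and $\nu$ denote the nuclear norms of a current and of a boundary. The letter $C$ denotes constants depending only on $k$ and on the constants in the definitions of Nagata dimension and Lipschitz connectedness.

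\begin{theorem}\label{t:main}
Let $Y$ be Lipschitz $(k-1)$-connected and let $X\subset Y$ be a closed set of finite Nagata dimension. For a metric $k$-current $T$ in $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $T$ is nuclear in $X$;
\item[(ii)] $\partial T$ is nuclear in $X$;
\item[(iii)] there is a rectifiable $k$-current $R$ in $Y$ with $\partial R=\partial T$;
\item[(iv)] $T$ is a limit in mass of normal currents in $Y$.
\end{itemize}
If they hold, then $\nu_b(T)\le C\,\M(T)$, and one can choose $R$ with $\M(R)\le C\,\nu(\partial T)$. The implication from {\rm(iv)} to {\rm(i)} needs no connectedness; in particular every normal current in $X$ is nuclear.
\end{theorem}

\begin{remark}
One can always take for $Y$ a Banach space containing $X$. One can take $Y=X$ for metric trees, Euclidean buildings and homogeneous Hadamard manifolds \cite{LS}, and for the Heisenberg group $\mathbb H^n$ when $k\le n$ \cite{WY}. For $k=1$ condition (ii) is automatic \cite{BCTVW}, which explains why the flat chain conjecture holds in that case.
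\end{remark}

The same argument identifies the boundaries of flat chains. For $k=1$ the next statement is the isomorphism theorem of \cite{BCTVW}, which is proved there with no assumption on the dimension of $X$.

\begin{theorem}\label{t:iso}
Let $X$ be Lipschitz $(k-1)$-connected and of finite Nagata dimension. The boundaries of the flat $k$-chains in $X$ are exactly the local, alternating, nuclear $k$-linear forms $Z$ on $\Lip(X)$, and
\[
C^{-1}\nu(Z)\le\inf\{\M(T):T\text{ is a flat chain and }\partial T=Z\}\le C\,\nu(Z).
\]
\end{theorem}

Both theorems are proved in Section~\ref{s:main}. We approximate currents by simplicial chains at all dyadic scales. The coefficients of these chains are the values of the current on a partition of unity, as in \cite{Whitney}, and the partitions come from Nagata covers, as in \cite{LS,BWY}. The costs of passing from one scale to the next are in general not summable. The new point is to expand the boundary into elementary tensors and to fill each of them \emph{starting from its own scale}. The errors made in this way cancel because the sum is local.

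In Section~\ref{s:nomass} we remove the assumption of finite mass. For $X=\R^d$ the result is \cite[Theorem A]{BDP}, of which we thus obtain a proof without singular integrals.

\begin{theorem}\label{t:nomass}
Let $X$ be Lipschitz $k$-connected and of finite Nagata dimension, and let $T$ be a $k$-current in $X$ of possibly infinite mass. Then $T$ is nuclear if and only if $T=R+\partial S$ with $R$ and $S$ rectifiable currents in $X$. The infimum of $\M(R)+\M(S)$ lies between $C^{-1}\nu_b(T)$ and $C\,\nu_b(T)$.
\end{theorem}

Section~\ref{s:infinite} is devoted to infinite-dimensional spaces. We first show that the assumption on the dimension cannot be dropped.

\begin{theorem}\label{t:hilbert}
For every $k\ge2$ there exist in $\ell^2$, with compact support,
\begin{itemize}
\item[(i)] a $k$-dimensional cycle that is not nuclear;
\item[(ii)] a flat $k$-chain whose boundary is not nuclear, and is not the boundary of any rectifiable current.
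\end{itemize}
\end{theorem}

In \cite[Theorem 1.1]{AM} it is shown that for $k<d$ a flat $k$-chain with finite mass in $\R^d$ is the restriction of a cycle. This was extended to Banach spaces for $k=1$ in \cite{BCTVW,ARB}, and \cite[\S1.3]{BCTVW} leaves open whether it extends for $k\ge2$. The proof in \cite{AM} completes the chain with a rectifiable current, which is impossible in general by Theorem~\ref{t:hilbert}(ii). The statement itself does extend.

\begin{theorem}\label{t:banach}
Let $T$ be a flat $k$-chain in an infinite-dimensional Banach space $Y$, and let $\eps>0$. There are a $k$-dimensional cycle $T'$ and a $\sigma$-compact linear subspace $V\subset Y$ such that $T=T'\llcorner V$ and $\M(T')\le(2+\eps)\M(T)$.
\end{theorem}

\section{Metric currents and nuclear forms}\label{s:prel}

\subsection{Metric currents}\label{ss:currents}
Let $\Lip(Y)$ and $\Lip_b(Y)$ be the spaces of Lipschitz and of bounded Lipschitz functions on $Y$. A \emph{metric $k$-current} is a current of finite mass in the sense of \cite{AK}. It is a multilinear form $T(f,\pi_1,\dots,\pi_k)$ on $\Lip_b(Y)\times\Lip(Y)^k$, with mass measure $\|T\|$ and mass $\M(T)=\|T\|(Y)$. By \cite[\S2 and Theorem 3.5]{AK}, $T$ extends to bounded Borel functions $f$, and:
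\begin{itemize}
\item $|T(f,\pi)|\le\prod_i\Lip(\pi_i)\int|f|\,d\|T\|$;
\item $T$ is alternating in $\pi$, and continuous under pointwise convergence of the $\pi_i$ with bounded Lipschitz constants;
\item (locality) $T(f,\pi)=0$ if some $\pi_i$ is constant on $\{f\ne0\}$;
\item (Leibniz rule) $T(f,uv,\dots)=T(fu,v,\dots)+T(fv,u,\dots)$ for $u,v\in\Lip_b(Y)$.
\end{itemize}
The boundary of $T$ is the $k$-linear form $\partial T(\pi_1,\dots,\pi_k):=T(1,\pi_1,\dots,\pi_k)$. The current $T$ is \emph{normal} if $\partial T$ is a metric $(k-1)$-current, and a \emph{cycle} if $\partial T=0$. Currents in a closed set $X\subset Y$ are regarded as currents in $Y$.

In Theorem~\ref{t:nomass}, a \emph{$k$-current of possibly infinite mass} is any multilinear form on $\Lip_b(X)\times\Lip(X)^k$ which is alternating in $\pi$ and vanishes whenever some $\pi_i$ is constant on a $\delta$-neighbourhood of $\{f\ne0\}$, for some $\delta>0$. In the usual definitions alternation follows from locality and continuity, see \cite[Proposition 2.4]{Lang}.

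\subsection{Nuclear forms}\label{ss:nuclear}
A \emph{molecule} of length $d(x,y)>0$ is the functional $(\delta_x-\delta_y)/d(x,y)$. The Lipschitz-free space $\F(X)$ is the closed span of the molecules, with the norm dual to the seminorm $\Lip(\cdot)$. Similarly $\F_b(X)$ is the closed span of the Dirac masses, with the norm dual to $\max\{\|f\|_\infty,\Lip(f)\}$. We refer to \cite{Weaver} for these spaces. Each $\beta\in\F(X)$ is a series of multiples of molecules, with the sum of the absolute values of the coefficients arbitrarily close to $\|\beta\|$. The same holds in $\F_b(X)$ with molecules and Dirac masses. An element of $\F(X)$ also belongs to $\F_b(X)$, with no larger norm.

A $k$-linear form $Z$ on $\Lip(X)$ is \emph{nuclear} if
\[
Z(\pi_1,\dots,\pi_k)=\sum_q\prod_{i=1}^k\langle\beta_{q,i},\pi_i\rangle,
\qquad \beta_{q,i}\in\F(X),\quad \sum_q\prod_{i=1}^k\|\beta_{q,i}\|<\infty ,
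\]
and $\nu(Z)$ is the infimum of the last sum. A form $T$ on $\Lip_b(X)\times\Lip(X)^k$ is \emph{nuclear} if it has such an expansion with an additional first factor in $\F_b(X)$; the corresponding norm is $\nu_b(T)$. This is the definition of \cite{BDP}.

Both norms are complete, and $\nu(\partial T)\le\nu_b(T)$. A nuclear form vanishes if some $\pi_i$ is constant. It is continuous under pointwise convergence of the $\pi_i$ with bounded Lipschitz constants, so it is determined by its values on bounded functions. We will use this without further comment.

A $k$-linear form $Z$ is \emph{local} if $Z(\pi)=0$ whenever the $\pi_i$ are bounded and two of the sets $\{\pi_i\ne0\}$ are at positive distance. The boundary of a current, even of infinite mass, is local: it suffices to split the first argument with a Lipschitz cutoff.

An \emph{atom} is a form $\beta=m_1\otimes\dots\otimes m_k$, where the $m_i$ are molecules with endpoints $x_i,y_i$. Its \emph{size} is the diameter of the set of all the $x_i$ and $y_i$. Every nuclear $Z$ can be written as
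\begin{equation}\label{e:atoms}
Z=\sum_q\lambda_q\beta_q,\qquad \beta_q\text{ atoms},\quad\sum_q|\lambda_q|\le2\nu(Z).
\end{equation}

\subsection{Nagata dimension and partitions of unity}\label{ss:nagata}
Following \cite{LS}, $X$ has \emph{finite Nagata dimension} if there are $n$ and $c$ with this property: for every $s>0$, $X$ is covered by nonempty sets $B_a$ of diameter at most $cs$, and each set of diameter at most $s$ meets at most $n+1$ of them.

Let $X$ be a closed subset of $Y$. For $j\in\Z$ put $r_j:=2^{-j}$, and take such a cover $(B_a)_{a\in A_j}$ with $s:=r_j/(c+1)$. Choose $p_a\in B_a$ and define on $Y$
\[
\rho_a:=\bigl(s/2-\dist(\cdot,B_a)\bigr)^+,\qquad
\theta_a:=\frac{\rho_a}{\max\{s/4,\ \sum_{b\in A_j}\rho_b\}} .
\]
Set also $W_j:=\{y\in Y:\dist(y,X)\le s/4\}$. If $\rho_a(y)>0$, then $B_a$ meets the part of $X$ within distance $s/2$ of $y$, which has diameter at most $s$. Hence $A_j$ is countable, by separability, and the functions $\theta_a$, $a\in A_j$, satisfy:
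\begin{itemize}
\item at each point at most $n+1$ of them are nonzero;
\item $\theta_a(y)\ne0$ implies $d(y,p_a)\le r_j$;
\item $\theta_a\ge0$, $\sum_a\theta_a\le1$ on $Y$, and $\sum_a\theta_a=1$ on $W_j$;
\item $\Lip(\theta_a)\le C/r_j$.
\end{itemize}
For $u\in\Lip_b(X)$ define $E_ju:=\sum_{a\in A_j}u(p_a)\theta_a\in\Lip_b(Y)$. Then
\begin{equation}\label{e:interp}
|E_ju-u|\le r_j\Lip(u)\ \text{ on }X,\qquad \Lip(E_ju|_X)\le C\Lip(u).
\end{equation}
The first bound is clear, and it gives the second for points with $d(x,x')>r_j$. For closer points, write $E_ju(x)-E_ju(x')=\sum_a(u(p_a)-u(x))(\theta_a(x)-\theta_a(x'))$.

\subsection{Lipschitz connectedness and simplices}\label{ss:simplices}
The space $Y$ is \emph{Lipschitz $l$-connected} if there is $\gamma$ such that, for $0\le i\le l$, every $L$-Lipschitz map $\mathbb S^i\to Y$ has a $\gamma L$-Lipschitz extension to the ball.

Suppose that $Y$ is Lipschitz $(k-1)$-connected. Then \emph{rectifiable $k$-currents in $Y$ are flat chains}. Indeed, such a current is the sum, in mass, of push-forwards of $L^1$ functions under Lipschitz maps defined on compact subsets of $\R^k$ \cite[Theorem 4.5]{AK}. These maps extend to $\R^k$ \cite[Theorem 1.5]{LS}, and the functions can be approximated by smooth ones.

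An \emph{$l$-simplex} is a tuple $\tau=(p_0,\dots,p_l)$ of points of $X$, with repetitions allowed. An \emph{$l$-chain} is a formal sum $c=\sum_\tau c_\tau\tau$ with $|c|:=\sum_\tau|c_\tau|<\infty$, and $\partial c$ is its usual simplicial boundary. A chain is a cycle if $\partial c=0$; for $l=0$ we require instead that its coefficients add up to $0$. If $c$ is a cycle, the cone $x*c$, obtained by inserting the point $x$ in front of each simplex, satisfies $\partial(x*c)=c$.

By induction on $l\le k$, we assign to each $l$-simplex $\tau$ a map $\sigma_\tau:\Delta^l\to Y$ with $\Lip(\sigma_\tau)\le C\diam\tau$. We require that $\sigma_{(p)}=p$, and that $\sigma_\tau$ agrees on each face of $\Delta^l$ with the map assigned to the corresponding face of $\tau$. A finite $k$-chain $c$ then gives a rectifiable current in $Y$,
\begin{equation}\label{e:real}
\cur c:=\sum_\tau c_\tau(\sigma_\tau)_\sharp\cur{\Delta^k},\qquad
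\M(\cur c)\le C\sum_\tau|c_\tau|(\diam\tau)^k .
\end{equation}

Regard $\pi\in\Lip_b(Y)^k$ as a map into $\R^k$, and let $\omega:=y_1\,dy_2\wedge\dots\wedge dy_k$. For a $(k-1)$-simplex $\tau$ put $\phi_\pi(\tau):=\int_{\Delta^{k-1}}(\pi\circ\sigma_\tau)^*\omega$, and extend $\phi_\pi$ linearly. Writing $C_\pi$ for constants that may also depend on $\pi$, we have
\begin{equation}\label{e:stokes}
|\phi_\pi(\tau)|\le C_\pi(\diam\tau)^{k-1},\qquad \partial\cur c(\pi)=\phi_\pi(\partial c).
\end{equation}
The identity is Stokes' theorem for Lipschitz maps.

\section{Proof of Theorem \ref{t:main} and Theorem \ref{t:iso}}\label{s:main}

In this section $X\subset Y$ is closed and has finite Nagata dimension. The first step is a bound on the nuclear norm of a current seen at a single scale.

\begin{lemma}\label{l:scale}
Let $U$ be a metric $l$-current in $Y$, $l\ge0$, and let $j_1,\dots,j_l\in\{j,j+1\}$. Let $g$ be a bounded Borel function vanishing outside $W_{j+1}$. Then the form
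\[
(u_1,\dots,u_l)\mapsto U(g,E_{j_1}u_1,\dots,E_{j_l}u_l)
\]
is nuclear in $X$, with norm at most $C\int|g|\,d\|U\|$.
\end{lemma}

\begin{proof}
For $l=0$ the form is a number and the bound is clear. Let $l\ge1$ and write $g=\sum_{a\in A_j}g\theta_a$. On $W_{j+1}$ we have
\[
E_{j_i}u_i=u_i(p_a)+\sum_{b\in A_{j_i}}\bigl(u_i(p_b)-u_i(p_a)\bigr)\theta_b .
\]
The partial sums converge pointwise with bounded Lipschitz constants. By locality and continuity, the form equals
\[
\sum_{a,b_1,\dots,b_l}U(g\theta_a,\theta_{b_1},\dots,\theta_{b_l})\prod_{i=1}^l\langle\delta_{p_{b_i}}-\delta_{p_a},u_i\rangle .
\]
Again by locality, we can restrict $g\theta_a$ to the set $G$ where all the $\theta_{b_i}$ are positive. Thus the coefficient is at most $Cr_j^{-l}\int_G|g|\theta_a\,d\|U\|$ in absolute value. If it is nonzero, then $d(p_{b_i},p_a)\le2r_j$ for all $i$. Each point belongs to at most $(n+1)^l$ of the sets $G$, and the bound follows.
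\end{proof}

For a normal current, the differences between consecutive scales become summable after an integration by parts. A similar device is used to integrate H\"older forms, see \cite{Zust}.

\begin{proposition}\label{p:nuclear}
Let $T$ be a metric $k$-current in $X$ which is a limit in mass of normal currents in $Y$. Then $T$ is nuclear in $X$ and $\nu_b(T)\le C\,\M(T)$.
\end{proposition}

\begin{proof}
Let $\chi_j$ be equal to $1$ on $W_{j+2}$, equal to $0$ outside $W_{j+1}$, and affine in $\dist(\cdot,X)$ in between. Then $\chi_{j+1}\le\chi_j$, $\Lip(\chi_j)\le C/r_j$, and the sets $G_j:=\{0<\chi_j<1\}$ are pairwise disjoint. For a metric $k$-current $U$ in $Y$ put
\[
U_j(f,\pi):=U(\chi_jE_jf,E_j\pi_1,\dots,E_j\pi_k).
\]
Let $D_j:=E_{j+1}-E_j$. We will use the expansions
\begin{equation}\label{e:exp}
E_jf=\sum_{a\in A_j}\langle\delta_{p_a},f\rangle\theta_a,\qquad
D_ju=\sum_{a\in A_j,\,b\in A_{j+1}}\langle\delta_{p_b}-\delta_{p_a},u\rangle\,\theta_a\theta_b\ \text{ on }W_{j+1}.
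\end{equation}
The functionals in the first sum have norm $1$ in $\F_b(X)$. Those in the nonzero terms of the second have norm at most $2r_j$ in $\F(X)$. Inserting the first expansion and applying Lemma~\ref{l:scale} to each term, we get
\begin{equation}\label{e:Uj}
\nu_b(U_j)\le C\,\M(U).
\end{equation}

Now let $N$ be normal. We claim that $(N_j)_{j\ge0}$ is a Cauchy sequence for $\nu_b$. With $\chi:=\chi_{j+1}$ we have
\begin{align*}
(N_{j+1}-N_j)(f,\pi)={}&N\bigl((\chi-\chi_j)E_jf,E_j\pi\bigr)+N(\chi D_jf,E_j\pi)\\
&+\sum_{i=1}^kN(\chi E_{j+1}f,E_{j+1}\pi_1,\dots,E_{j+1}\pi_{i-1},D_j\pi_i,E_j\pi_{i+1},\dots,E_j\pi_k).
\end{align*}
By \eqref{e:exp} and Lemma~\ref{l:scale}, the first two terms have nuclear norm at most $C\int(\chi_j-\chi_{j+1})\,d\|N\|$ and $Cr_j\M(N)$, respectively.

Up to sign, the $i$-th term of the sum is $N(\chi u,v,w)$, where $u:=E_{j+1}f$, $v:=D_j\pi_i$, and $w$ lists the other $k-1$ arguments. The Leibniz rule gives
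\[
N(\chi u,v,w)=\partial N(\chi uv,w)-N(\chi v,u,w)-N(uv,\chi,w).
\]
By locality, the $(k-1)$-current $N(\cdot,\chi,\cdot)$ has mass measure at most $Cr_j^{-1}\|N\|\llcorner G_{j+1}$, and $G_{j+1}\subset W_{j+1}$. In each of the three terms we expand the first argument by \eqref{e:exp} and apply Lemma~\ref{l:scale}. Since $v$ contributes a factor $r_j$, their nuclear norms are at most
\[
Cr_j\M(\partial N),\qquad Cr_j\M(N),\qquad C\|N\|(G_{j+1}).
\]
All these bounds are summable over $j\ge0$, and the claim is proved.

By \eqref{e:Uj}, $\nu_b(T_j-N_j)\le C\,\M(T-N)$ for all $j$. As $\M(T-N)$ can be made arbitrarily small, $(T_j)$ is a Cauchy sequence too. Since $\chi_j=1$ on $X$, \eqref{e:interp} shows that $T_j(f,\pi)\to T(f,\pi)$ for bounded arguments. Hence $T$ is the limit of $T_j$ in the norm $\nu_b$, and \eqref{e:Uj} gives the estimate.
\end{proof}

We turn to the converse, and assume from now on that $Y$ is Lipschitz $(k-1)$-connected. Given a nuclear $k$-linear form $Z$ on $\Lip(X)$, we define a $(k-1)$-chain and a $k$-chain by
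\begin{align*}
\tilde P_jZ&:=\sum_{a\in A_j^k}Z(\theta_{a_1},\dots,\theta_{a_k})\,(p_{a_1},\dots,p_{a_k}),\\
\tilde H_jZ&:=\sum_{a\in A_j^k,\ b\in A_{j+1}^k}Z(\theta_{a_1}\theta_{b_1},\dots,\theta_{a_k}\theta_{b_k})
\sum_{i=1}^k(-1)^{i-1}(p_{a_1},\dots,p_{a_i},p_{b_i},\dots,p_{b_k}).
\end{align*}
We also need their truncations. To define $P_jZ$ we keep only the indices $a$ for which the set of the points $p_{a_i}$ has diameter at most $3r_j$. To define $H_jZ$ we keep only the indices $(a,b)$ for which the set of all the points $p_{a_i},p_{b_i}$ has diameter at most $3r_j$.

\begin{lemma}\label{l:atoms}
The four operators above are linear, with norm at most $Cr_j^{-k}$ with respect to $\nu$ and $|\cdot|$. Moreover:
\begin{itemize}
\item[(i)] $\tilde P_jZ$ is a cycle and $\partial\tilde H_jZ=\tilde P_{j+1}Z-\tilde P_jZ$;
\item[(ii)] if $Z$ is local, or is an atom of size at most $r_j$, then $P_jZ=\tilde P_jZ$ and $H_jZ=\tilde H_jZ$;
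\item[(iii)] if $\beta$ is an atom of size $s$, then $P_j\beta$ and $H_j\beta$ are finite chains and
\[
|P_j\beta|+|H_j\beta|\le Cr_j^{-k}\min\{1,r_j/s\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta=m_1\otimes\dots\otimes m_k$ be an atom, where $m_i$ has endpoints $x_i,y_i$ and length $\ell_i$. Only boundedly many of the functions $\theta_a$ and $\theta_a\theta_b$ are nonzero at $x_i$ or at $y_i$. Hence
\[
\sum_a|\langle m_i,\theta_a\rangle|+\sum_{a,b}|\langle m_i,\theta_a\theta_b\rangle|\le\frac C{\max\{\ell_i,r_j\}} .
\]
So each of the four chains associated with $\beta$ is a finite sum, and the absolute values of its coefficients add up to at most
\begin{equation}\label{e:coeff}
Cr_j^{-k}\prod_{i=1}^k\min\{1,r_j/\ell_i\}.
\end{equation}
Together with \eqref{e:atoms}, this gives the bound on the operators.

(i) It is enough to consider an atom. The coefficients of $\tilde H_j\beta$ define a chain with vertices in $A_j\times A_{j+1}$. It is the tensor product of $k$ vectors whose entries add up to $\langle m_i,1\rangle=0$, and is therefore a cycle. The vertex maps $(a,b)\mapsto p_a$ and $(a,b)\mapsto p_b$ send it to $\tilde P_j\beta$ and to $\tilde P_{j+1}\beta$. The prism operator between these two maps sends it to $\tilde H_j\beta$, and (i) follows.

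(ii) If $Z$ is local, the points occurring in a term with nonzero coefficient have mutual distances at most $2r_j$. If $Z$ is an atom of size $s\le r_j$, each of these points is within $r_j$ of some $x_i$ or $y_i$. Their mutual distances are then at most $s+2r_j\le3r_j$.

(iii) By \eqref{e:coeff} we may assume that $r_j\le s/10$. Suppose that one of the truncated sums has a nonzero term. Then there are $z_i\in\{x_i,y_i\}$ with mutual distances at most $5r_j$, so that $s\le5r_j+2\max_i\ell_i$. Thus $\ell_i\ge s/4$ for some $i$, and \eqref{e:coeff} gives the estimate.
\end{proof}

The next lemma shows that the cycles $P_jZ$, once realized in $Y$, approximate $Z$.

\begin{lemma}\label{l:consistent}
Let $Z$ be nuclear, local, and alternating in its last $k-1$ arguments. Then $\phi_\pi(P_jZ)\to Z(\pi|_X)$ as $j\to+\infty$, for every $\pi\in\Lip_b(Y)^k$.
\end{lemma}

\begin{proof}
By \eqref{e:atoms}, Lemma~\ref{l:atoms}(iii) and dominated convergence,
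\begin{equation}\label{e:small}
r_j^k\,|P_jZ|\to0 .
\end{equation}
Put $(g_1,\dots,g_k):=(1,\pi_2,\dots,\pi_k)$, and for $\tau=(p_1,\dots,p_k)$ let
\[
\psi(\tau):=\frac{\pi_1(p_1)}{(k-1)!}\det\bigl(g_l(p_i)\bigr)_{l,i}.
\]
We first show that $\phi_\pi(P_jZ)-\psi(P_jZ)\to0$. For $k=1$ we have $\psi=\phi_\pi$, so let $k\ge2$.

Let $L_\tau$ be the affine map that agrees with $\pi\circ\sigma_\tau$ at the vertices. Then $\int L_\tau^*\omega$ differs from $\psi(\tau)$ by at most $C_\pi(\diam\tau)^k$. The linear homotopy $h_\tau$ from $L_\tau$ to $\pi\circ\sigma_\tau$ has Lipschitz constant at most $C_\pi\diam\tau$, and its construction commutes with taking faces. For a $(k-2)$-simplex $\tau'$ let $e(\tau'):=\int_{[0,1]\times\Delta^{k-2}}h_{\tau'}^*\omega$. Stokes' theorem on $[0,1]\times\Delta^{k-1}$ gives
\[
|\phi_\pi(\tau)-\psi(\tau)-e(\partial\tau)|\le C_\pi(\diam\tau)^k .
\]
The function $e$ is bounded on the simplices of diameter at most $3r_j$, and $P_jZ$ is a cycle. Therefore $|\phi_\pi(P_jZ)-\psi(P_jZ)|\le C_\pi r_j^k|P_jZ|$, which tends to $0$ by \eqref{e:small}.

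Since $P_jZ=\tilde P_jZ$, expanding the determinant yields
\[
\psi(P_jZ)=\frac1{(k-1)!}\sum_{\varsigma}\sgn(\varsigma)\,
Z\bigl(E_j(\pi_1g_{\varsigma(1)}),E_jg_{\varsigma(2)},\dots,E_jg_{\varsigma(k)}\bigr),
\]
where $\varsigma$ ranges over the permutations of $\{1,\dots,k\}$ and all functions are restricted to $X$. As $E_jg_1=1$ on $X$, the terms with $\varsigma(1)\ne1$ vanish. By alternation the right-hand side reduces to $Z(E_j\pi_1,\dots,E_j\pi_k)$, and this tends to $Z(\pi|_X)$ by \eqref{e:interp}.
\end{proof}

We can now construct the filling on which both theorems rest.

\begin{proposition}\label{p:fill}
Let $Z=\sum_q\lambda_q\beta_q$, with $\beta_q$ atoms in $X$ and $\sum_q|\lambda_q|<\infty$. Assume that $Z$ is local and alternating in its last $k-1$ arguments. Then there is a rectifiable $k$-current $R$ in $Y$ such that
\begin{itemize}
\item[(i)] $\partial R(\pi)=Z(\pi|_X)$ for all $\pi\in\Lip(Y)^k$;
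\item[(ii)] $\M(R)\le C\sum_q|\lambda_q|$;
\item[(iii)] if all the endpoints of the atoms lie in a ball $B(o,\rho)$, then $R$ is supported in $B(o,C\rho)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\beta$ be an atom of size $s$, let $x$ be one of its endpoints, and let $J=J(\beta)$ be the integer with $r_{J+1}<s\le r_J$. For $j\le J$ the chain $P_j\beta$ is a cycle, by Lemma~\ref{l:atoms}, and the simplices of $x*P_j\beta$ have diameter at most $3r_j$. For $h\in\Z$ define the finite $k$-chain
\[
c_h(\beta):=
\begin{cases}
x*P_h\beta&\text{if }h\le J,\\[2pt]
x*P_J\beta+\sum_{J\le j<h}H_j\beta&\text{if }h>J.
\end{cases}
\]
By \eqref{e:real} and Lemma~\ref{l:atoms}(iii), we have $\M(\cur{x*P_j\beta})\le C$ for $j\le J$, and
\[
\sum_{j\ge J}\M(\cur{H_j\beta})\le C\sum_{j\ge J}r_j/s\le C .
\]
Hence $\M(\cur{c_h(\beta)})\le C$ for all $h$, and $\cur{c_h(\beta)}$ converges in mass as $h\to+\infty$. The limit $R(\beta)$ is rectifiable and is supported in $B(x,Cs)$. Set
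\[
R_h:=\sum_q\lambda_q\cur{c_h(\beta_q)},\qquad R:=\sum_q\lambda_qR(\beta_q).
\]
Then $R$ is rectifiable and satisfies (ii) and (iii). By dominated convergence, $\M(R_h-R)\to0$.

To compute the boundary, consider the linear operators
\[
\Gamma_j:=\partial H_j-P_{j+1}+P_j ,
\]
which measure the error caused by the truncation. Lemma~\ref{l:atoms}(i),(ii) gives
\begin{equation}\label{e:defect}
\Gamma_j\beta=0\ \text{ for }j<J(\beta),\qquad \Gamma_jZ=0\ \text{ for all }j .
\end{equation}
The first identity shows that, in both cases of the definition of $c_h(\beta)$,
\[
\partial c_h(\beta)=P_h\beta+\sum_{j<h}\Gamma_j\beta .
\]
Fix $\pi\in\Lip_b(Y)^k$. The simplices of $\Gamma_j\beta$ have diameter at most $3r_j$, and $|\Gamma_j\beta|\le Cr_j^{-k}$. So \eqref{e:stokes} gives $|\phi_\pi(\Gamma_j\beta)|\le C_\pi/r_j$, uniformly in $\beta$. Since $\sum_{j<h}1/r_j<\infty$, we may exchange the sums over $q$ and $j$. Using \eqref{e:stokes} and the second identity in \eqref{e:defect}, we obtain
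\[
\partial R_h(\pi)=\phi_\pi(P_hZ)+\sum_{j<h}\phi_\pi(\Gamma_jZ)=\phi_\pi(P_hZ).
\]
Letting $h\to+\infty$, Lemma~\ref{l:consistent} gives (i) for bounded $\pi$. The general case follows by truncation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Condition (i) implies (ii) because $\nu(\partial T)\le\nu_b(T)$. Assume (ii). The form $\partial T$ is local and alternating, so \eqref{e:atoms} and Proposition~\ref{p:fill} give (iii), with $\M(R)\le C\nu(\partial T)$.

If (iii) holds, then $T-R$ is a cycle, hence normal, while $R$ is a flat chain in $Y$ by \S\ref{ss:simplices}. This gives (iv). Finally, Proposition~\ref{p:nuclear}, which does not use the connectedness of $Y$, shows that (iv) implies (i) and the bound on $\nu_b(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
Take $Y=X$. If $T$ is a flat chain, then $\partial T$ is local and alternating, and $\nu(\partial T)\le C\,\M(T)$ by Proposition~\ref{p:nuclear}. Conversely, by \eqref{e:atoms} and Proposition~\ref{p:fill}, every $Z$ as in the statement is the boundary of a rectifiable current of mass at most $C\nu(Z)$, and this current is a flat chain.
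\end{proof}

\section{Proof of Theorem \ref{t:nomass}}\label{s:nomass}

Here $Y=X$. If $R$ and $S$ are rectifiable, they are flat chains, and Proposition~\ref{p:nuclear} gives
\[
\nu_b(R+\partial S)\le\nu_b(R)+\nu(\partial S)\le C(\M(R)+\M(S)).
\]
For the converse we cut $T$ into pieces of unit diameter and apply Proposition~\ref{p:fill} twice to each piece.

Let $T$ be nuclear, and for $a\in A_0$ put $T_a(f,\pi):=T(\theta_af,\pi)$. We expand $T$ so that each first factor $\alpha$ is a Dirac mass or a molecule. The functional $f\mapsto\langle\alpha,\theta_af\rangle$ has norm at most $C$ in $\F_b(X)$, and it is nonzero for at most $2(n+1)$ indices $a$. Hence
\begin{equation}\label{e:pieces}
T=\sum_aT_a,\qquad\sum_a\nu_b(T_a)\le C\,\nu_b(T).
\end{equation}

Fix $a$. For $\rho\ge1$ let $\zeta_\rho:X\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B(p_a,\rho)$ and to $0$ outside $B(p_a,\rho+1)$. Put $L_\rho u:=\zeta_\rho\,(u-u(p_a))$, so that
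\[
\max\{\|L_\rho u\|_\infty,\Lip(L_\rho u)\}\le(\rho+2)\Lip(u).
\]
Consequently, if $\alpha$ belongs to $\F_b(X)$ or to $\F(X)$, then $\alpha\circ L_\rho$ belongs to the Lipschitz-free space of the closed ball $B(p_a,\rho+1)$, with norm at most $(\rho+2)\|\alpha\|$.

The function $\pi_i-L_2\pi_i$ is constant on the $1$-neighbourhood of $\{\theta_a\ne0\}$. Thus $\partial T_a(\pi)=\partial T_a(L_2\pi_1,\dots,L_2\pi_k)$. It follows that $\partial T_a$ is a series of atoms with endpoints in $B(p_a,3)$, with coefficients of absolute sum at most $C\nu_b(T_a)$. By Proposition~\ref{p:fill} there is a rectifiable current $R_a$ with
\[
\partial R_a=\partial T_a,\qquad\M(R_a)\le C\nu_b(T_a),
\]
supported in $B(p_a,\rho)$ for some $\rho\ge1$ that depends only on the same data as $C$.

Let $U_a:=T_a-R_a$. Proposition~\ref{p:nuclear} gives $\nu_b(U_a)\le C\nu_b(T_a)$. Moreover $U_a(1,\cdot)=0$, and $U_a(f,\cdot)$ depends only on the values of $f$ on $B(p_a,\rho)$. Therefore $U_a(f,\pi)=U_a(L_\rho f,\pi)$. So $U_a$ is a nuclear $(k+1)$-linear form on $\Lip(X)$, with $\nu(U_a)\le C\nu_b(T_a)$.

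This form is alternating in its last $k$ arguments. It is also local, by the locality of $T$ and $R_a$, after splitting $f$ with a cutoff when the two separated sets belong to two of the $\pi_i$. Proposition~\ref{p:fill}, with $k+1$ in place of $k$, gives a rectifiable current $S_a$ with $\partial S_a=U_a$ and $\M(S_a)\le C\nu_b(T_a)$.

By \eqref{e:pieces}, the currents $R:=\sum_aR_a$ and $S:=\sum_aS_a$ are rectifiable, $T=R+\partial S$, and $\M(R)+\M(S)\le C\nu_b(T)$.\qed

\section{Flat chains in infinite dimension}\label{s:infinite}

The mass of a metric current is computed with simple covectors, and in high dimension it can be much smaller than the classical mass. Our examples exploit this gap. A related phenomenon, the failure in Hilbert space of polyhedral approximation with convergence of masses, is announced in \cite[\S1.3]{BCTVW}.

\begin{proof}[Proof of Theorem \ref{t:hilbert}]
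Let $N\ge1$ and $D:=2N+k-2$. For $1\le i\le N$ consider the $k$-tuple of indices
\[
I_i:=(2i-1,\,2i,\,2N+1,\dots,D).
\]
For orthonormal vectors $e_1,\dots,e_D$ let $\xi:=\sum_{i=1}^N\bigwedge_{l\in I_i}e_l$. Expanding the determinants and applying the Cauchy--Schwarz inequality in $i$, we find for all covectors $v_1,\dots,v_k$
\begin{equation}\label{e:simple}
|\langle\xi,v_1\wedge\dots\wedge v_k\rangle|\le k!\,|v_1|\cdots|v_k| .
\end{equation}

Next let $y_1,\dots,y_D$ be orthonormal linear functionals on $\ell^2$, and put $\pi^i:=(y_l)_{l\in I_i}$. The function $\sum_lc_ly_l$ is $1$-Lipschitz when $\sum_lc_l^2=1$. Hence $\sum_l\langle\beta,y_l\rangle^2\le\|\beta\|^2$ for every $\beta\in\F(\ell^2)$. By the Cauchy--Schwarz inequality, nuclear forms $T$ and $Z$ in $\ell^2$ satisfy
\begin{equation}\label{e:test}
\sum_{i=1}^N|T(f_i,\pi^i)|\le\nu_b(T)\max_i\max\{\|f_i\|_\infty,\Lip(f_i)\},\qquad
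\sum_{i=1}^N|Z(\pi^i)|\le\nu(Z).
\end{equation}
For each integer $h\ge1$ we now take $N:=2^{8h}$ and $\rho:=N^{-3/4}$, and we work in a finite-dimensional subspace $V_h\subset\ell^2$. These subspaces are chosen mutually orthogonal.

(i) Let $V_h=\R^{2D}$, with coordinates $(x_l,y_l)$, and consider the torus $(x_l,y_l)=\rho(\cos t_l,\sin t_l)$. Let $\mu$ be its normalized volume measure and let $e_l:=\rho^{-1}\partial/\partial t_l$. Set $T_h:=\xi\mu$. This current is a sum of $N$ averages of oriented $k$-tori, so it is a cycle. By \eqref{e:simple} and Rademacher's theorem on the torus, $\M(T_h)\le k!$. Since $\rho\sqrt D\to0$ as $h\to\infty$, the current $T:=\sum_h2^{-h}T_h$ is a cycle with compact support.

Fix $h$ and let $f_i:=\prod_{l\in I_i}\eta(x_l/\rho)$, where $\eta$ is the truncation to $[-1,1]$. Then $|f_i|\le1$ and $\Lip(f_i)\le k/\rho$. The functions $\pi^i$ vanish on all the other subspaces, so
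\[
T(f_i,\pi^i)=2^{-h}\int\prod_{l\in I_i}\cos^2t_l\,d\mu=2^{-h-k}.
\]
If $T$ were nuclear, \eqref{e:test} would give $\nu_b(T)\ge2^{-h-k}N\rho/k=2^{h-k}/k$ for every $h$, which is absurd.

(ii) Let $V_h=\R^D$, with standard basis $e_l$ and coordinates $y_l$. Let $\mu$ be the normalized Lebesgue measure on $[0,\rho]^D$. Then $T_h:=\xi\mu$ is normal and $\M(T_h)\le k!$. Thus $T:=\sum_h2^{-h}T_h$ is a flat chain with compact support. For each $h$ we have $\sum_i\partial T(\pi^i)=2^{-h}N=2^{7h}$, so $\partial T$ is not nuclear by \eqref{e:test}. Every rectifiable current in a complete separable metric space is nuclear \cite[Section 6]{BDP}, and so is its boundary. Hence $\partial T$ is not such a boundary.
\end{proof}

As in \cite[Section 3]{AM}, we prove Theorem~\ref{t:banach} by expanding the current into a series and translating the terms so that they become singular with respect to $\|T\|$. In infinite dimension a translation achieves this for any normal current, so no polyhedral approximation is needed.

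We use the product of a current with an interval, see \cite[\S10]{AK} and \cite[\S2.3]{Wenger}. Let $S$ be the boundary of a normal $k$-current with bounded support in a Banach space $Y$. Let $w\in Y$, and write $u_t(x):=u(x+tw)$. Then
\[
\Pi_wS(f,\pi):=\sum_{i=1}^k(-1)^{i+1}\int_0^1S\bigl(f_t\,\partial_t\pi_{i,t},\pi_{1,t},\dots,\widehat{\pi_{i,t}},\dots,\pi_{k,t}\bigr)\,dt
\]
defines a normal $k$-current with $\partial\Pi_wS=(\mathrm t_w)_\sharp S-S$, where $\mathrm t_w$ is the translation by $w$. The formula shows that, for every Borel set $B$,
\begin{equation}\label{e:prism}
\|\Pi_wS\|(B)\le k\|w\|\int_0^1\|S\|(B-tw)\,dt .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:banach}]
We may assume $T\ne0$. Multiplication by cutoffs shows that normal currents with bounded support are dense in mass among normal currents. So we can write $T=\sum_iN_i$, where the $N_i$ are normal with bounded support and $\sum_i\M(N_i)\le(1+\eps/2)\M(T)$.

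The measures $\|N_i\|$ and $\|\partial N_i\|$ are all concentrated on one $\sigma$-compact set. Its linear span $V$ is $\sigma$-compact too, and thus $V\ne Y$ by Baire's theorem. Choose $w_i\in Y\setminus V$ so small that $k\sum_i\|w_i\|\M(\partial N_i)\le\eps\M(T)/2$, and put
\[
N_i':=(\mathrm t_{w_i})_\sharp N_i-\Pi_{w_i}\partial N_i,\qquad T':=T-\sum_iN_i'.
\]
By \eqref{e:prism}, $\sum_i\M(N_i')\le(1+\eps)\M(T)$, which gives the bound on $\M(T')$. Since $\partial N_i'=\partial N_i$, we have $\partial T'=0$. Finally, $V-tw_i$ is disjoint from $V$ for $t>0$. By \eqref{e:prism} again, $\|N_i'\|(V)=0$ for all $i$. Therefore $T'\llcorner V=T\llcorner V=T$.
\end{proof}

Theorem~\ref{t:hilbert} shows that in $\ell^2$ condition (iv) of Theorem~\ref{t:main} implies none of the other three. We have not settled whether (i) still implies (iv), because the constant in Proposition~\ref{p:fill} depends on the dimension.

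\begin{question}
{\rm Let $k\ge2$. Is every nuclear $k$-current of finite mass in $\ell^2$ a flat chain?}
\end{question}

\end{document}
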